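\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\W}{\mathcal W}
\newcommand{\p}{\mathsf p}
\newcommand{\q}{\mathsf q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{An ADE Classification of Quantum Dilogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A quantum dilogarithm over a self-dual abelian group is a unimodular
function satisfying an inversion relation and Faddeev's operator pentagon
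relation. We determine all of them over the groups $\R\times G$ with $G$
finite, assuming only measurability. They are indexed by the simply laced
Dynkin diagrams, and $G$ must be the discriminant group of the root
lattice. Type $A$ gives the families of Faddeev and of Andersen and
Kashaev, and each diagram of type $D$ or $E$ gives an isolated solution.
In particular, the dilogarithms of complex Chern--Simons theory at level
$N$ are the only ones over their group exactly when $N=3$ or $N\geq5$.
\end{abstract}

\maketitle

Let $G$ be a finite abelian group with a nondegenerate quadratic form,
namely an even function $\gamma_G:G\to\mathrm U(1)$ such that
$\gamma_G(g+g')/\gamma_G(g)\gamma_G(g')$ is a nondegenerate bicharacter.
The group $A=\R\times G$ then carries the \emph{Gaussian}
$\gamma(x,g)=e^{\pi ix^2}\gamma_G(g)$, and is identified with its dual by
$\la x,y\ra=\gamma(x+y)/\gamma(x)\gamma(y)$. A function $f\in L^\infty(A)$
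acts on $L^2(A)$ in three ways: by the multiplication operator $f(\q)$, by
the Fourier multiplier $f(\p)$, and by
$f(\p+\q)=\gamma(\q)^{-1}f(\p)\gamma(\q)$. Following Andersen and Kashaev
\cite{AK}, a \emph{quantum dilogarithm} over $A$ is a measurable function
$\varphi:A\to\mathrm U(1)$ such that
\begin{gather}
\varphi(x)\varphi(-x)=\kappa\,\gamma(x)\quad\text{for a constant }\kappa,
\label{inv}\\
\varphi(\p)\varphi(\q)=\varphi(\q)\varphi(\p+\q)\varphi(\p).\label{pent}
\end{gather}

The first example was found by Faddeev \cite{Fad,FKV} over $\R$. It
implements the diagonal exchanges in the quantization of Teichm\"uller
space by Chekhov and Fock \cite{CF} and by Kashaev \cite{Kas}. Andersen
and Kashaev gave a family of examples over $\R\times\Z/N$, which governs
$\mathrm{SL}_2(\C)$ Chern--Simons theory at level $N$; see also
\cite{Dim}. Examples over other groups are described in \cite{GK,BKMS},
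and an analogue for finite groups is studied in \cite{RW}. Since the
constructions of \cite{AK} take a quantum dilogarithm as their input, one
wants to know which groups carry one, and how many.

There is an algebraic precedent. Bai \cite{Bai} proved that the coordinate
changes between Chekhov--Fock algebras are essentially unique. His key
step expands the pentagon relation as a Laurent series, and reads off from
the first nonconstant term that a certain rational function is $1+qX$. In
that setting the parameter $q$ and the rationality of the function are
given in advance. The equations \eqref{inv} and \eqref{pent} provide
neither a parameter nor any regularity, and we know of no published
classification of their solutions.

Let $\Lambda$ be a root lattice of type $A_{N-1}$ ($N\geq1$), $D_n$
($n\geq4$), $E_6$, $E_7$ or $E_8$. Its discriminant group
$G_\Lambda=\Lambda^*/\Lambda$ has the quadratic form
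$e^{\pi i(\lambda,\lambda)}$. In Section~\ref{sect:ADE} we define a
function $\Phi_\Lambda$ on $\R\times G_\Lambda$ by an explicit finite
product. In type $A_{N-1}$ it depends on a parameter $b$ with $\Re b>0$,
where $|b|=1$, or else $b$ is real and $N\leq2$. The published examples
over the groups $\R\times G$ are of this type. In types $D$ and $E$ there
is no parameter.

\begin{theorem}\label{thm:exist}
Every $\Phi_\Lambda$ is a quantum dilogarithm over $\R\times G_\Lambda$.
\end{theorem}

Two elementary operations produce further examples. One is the reflection
$\varphi(x)\mapsto\varphi(-x)$. The other, for $a\in G$ with $2a=0$,
replaces $\varphi(x)$ by $\varphi(x+a)$ and $\gamma$ by
$\gamma\la a,\cdot\ra$. Our main result is that there are no other
examples.

\begin{theorem}\label{thm:main}
Let $\varphi$ be a quantum dilogarithm over $\R\times G$. Then there exist
a lattice $\Lambda$ as above (with a parameter $b$ in type $A$), an
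element $a\in G$ with $2a=0$, an isometry
$\iota:(G,\gamma_G\la a,\cdot\ra)\to G_\Lambda$ and a sign, such that
$$\varphi(x,g)=\Phi_\Lambda\bigl(\pm x,\iota(g+a)\bigr)$$
almost everywhere.
\end{theorem}

\begin{corollary}\label{cor}
The group $\R\times G$ carries a quantum dilogarithm if and only if the
bicharacter of $G$ is isomorphic to that of some $G_\Lambda$. In
particular, $G$ must be cyclic or $\Z/2\times\Z/2$.

For the level $N$ group $\R\times G_{A_{N-1}}$ of \cite{AK}, all quantum
dilogarithms have type $A$ when $N=3$ or $N\geq5$. The other types that
occur are $E_8$ for $N=1$, $E_7$ for $N=2$, and
$D_7,D_{11},D_{15},\dots$ for $N=4$.
\end{corollary}

The proof of Theorem~\ref{thm:main} has two parts. The first shows that
\eqref{pent} forces $\varphi$ to be meromorphic; it starts from a
commutative Banach algebra attached to $\varphi$. The second applies Bai's
argument, with the poles of the Fourier transform of $\varphi$ in the role
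of the exponents of a Laurent series. Every pole which is not a sum of two
other nonzero poles gives a difference equation with a factor $1+qX$.
There can be up to three such poles, and they turn out to be the ends of a
Dynkin diagram.

Closset, Kim and Willett \cite{CKW} computed supersymmetric partition
functions on Seifert manifolds, including the quotients of $S^3$ by finite
subgroups of $\mathrm{SU}(2)$, and tested dualities between them. We
expect $\Phi_\Lambda$ to be their chiral multiplet on the quotient of type
$\Lambda$, but we do not use this. Our argument needs $|\varphi|=1$, and
says nothing about non-unitary solutions or about groups such as $\R^2$.

\section{Root lattices and their dilogarithms}\label{sect:ADE}

Write $e(x)=e^{2\pi ix}$ and $\N=\{0,1,\dots\}$. Both $\gamma$ and
$\la\ ,\ \ra$ extend holomorphically to $A_\C=\C\times G$. For $z\in A_\C$
we denote the first coordinate by $\dot z$. The symbols $\Re z$, $\Im z$
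refer to $\dot z$, and $\bar z$ conjugates only this coordinate. We view
$\C$ as the subgroup $\C\times\{0\}$, and $\gamma_G$ as a function on
$A_\C$. For $\tau=(-ib,g)$ with $\Re b>0$, set
$\tau^\perp=\{\sigma\in A_\C:\la\tau,\sigma\ra=1\}$. Since
$\la\tau,\cdot\ra$ maps $\C$ onto $\C^*$,
\begin{equation}\label{perp}
\tau^\perp\text{ projects onto }G,\text{ with kernel }(i/b)\Z .
\end{equation}

We attach to $\Lambda$ a number $Q>0$ and elements $\tau_j=(-ib_j,g_j)$ of
$\C\times G_\Lambda$, one for each end of the diagram.

\emph{Type $A_{N-1}$.} Here $G=\Z/N$ and
$\gamma_G(g)=e^{\pi i(N-1)g^2/N}$. Take $g_1=1$, $g_2=-1$,
$b_1=b/\sqrt N$, $b_2=1/(b\sqrt N)$ and $Q=b_1+b_2$.

\emph{Types $D$ and $E$.} The diagram consists of a central node and three
arms with $p_j-1$ nodes, where $p_j\geq2$ and
$\epsilon=\sum1/p_j-1>0$. Take $Q=\sqrt\epsilon$ and $b_j=1/(p_jQ)$, and
let $g_j$ be the class of the fundamental weight at the end of the $j$-th
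arm. The Cartan matrix and its inverse show that $G$ is generated by the
$g_j$, with defining relations and form
\begin{equation}\label{disc}
\begin{gathered}
p_jg_j=g_1+g_2+g_3,\\
\gamma_G(g_j)=e^{\pi i(b_j^2+1-1/p_j)},\qquad
\la g_j,g_k\ra=e(b_jb_k)\quad(j\neq k).
\end{gathered}
\end{equation}
In particular $\delta=p_j\tau_j$ does not depend on $j$.

Set $c=iQ/2$ and $K=2c$, and let $L$ be the group generated by the
$\tau_j$. Then $K=-\tau_1-\tau_2$ in type $A$, and
$K=\delta-\tau_1-\tau_2-\tau_3$ otherwise. Let $m(\sigma)$ be the number
of ways to write
\begin{equation}\label{reps}
\sigma=n_1\tau_1+n_2\tau_2+n_3\tau_3,\qquad n_j\in\N,\quad n_3<p_3,
\end{equation}
where the third term is omitted in type $A$. Finally, put
$\chi(\sigma)=m(\sigma)-m(K-\sigma)$. In types $D$ and $E$, the group $L$
is the Picard group of a weighted projective line \cite{GL} and $\chi$ is
its Euler characteristic, which explains the notation.

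\begin{lemma}\label{lem:frame}
We have $m(-\bar\sigma)=m(\sigma)$. For $\tau=\tau_j$ we have
$\gamma(\tau)\la\tau,c\ra=-1$ and
\begin{equation}\label{RR}
\chi(\sigma)-\chi(\sigma-\tau)=
\begin{cases}1&\text{if }\sigma\in\tau^\perp,\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
The value of $\gamma(\tau)\la\tau,c\ra$, and the relations
$\la\tau_j,\tau_k\ra=1$ for $j\neq k$, follow from the definitions.

In type $A$, \eqref{perp} gives $\tau_1^\perp=\Z\tau_2$. For $\tau=\tau_1$
the left side of \eqref{RR} counts the $n\in\N$ with $\sigma=n\tau_2$,
together with those with $\sigma=-(n+1)\tau_2$. This proves \eqref{RR} for
$\tau_1$, and symmetrically for $\tau_2$. By the condition on $b$, the map
$\sigma\mapsto-\bar\sigma$ permutes $\tau_1$ and $\tau_2$.

In types $D$ and $E$ we have $\la\tau_j,\tau_j\ra=e(-1/p_j)$. Any two of
the $g_j$ generate $G$, and $i/b_j=p_jK$, so $\tau_j^\perp\subset L$ by
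\eqref{perp}. A relation $\sum n_j\tau_j=0$ forces $p_j\mid n_j$ and
$\sum n_j/p_j=0$. Hence
$\chi'(\sum n_j\tau_j)=1+\sum\lfloor n_j/p_j\rfloor$ is well defined on
$L$. Counting the solutions of \eqref{reps} gives $m=\max(\chi',0)$, and
$\chi'(K-\sigma)=-\chi'(\sigma)$. So $\chi=\chi'$ on $L$ and $\chi=0$
elsewhere, which gives \eqref{RR}. Lastly, $-1$ acts on $G_\Lambda$ by a
diagram automorphism, so $\sigma\mapsto-\bar\sigma$ permutes the $\tau_j$
and preserves the $p_j$.
\end{proof}

For $\Re\nu>0$, Faddeev's function
$$\Phi^{\mathrm F}_\nu(z)=\exp\int_{\R+i0}
\frac{e^{-2izw}}{4\sinh(\nu w)\sinh(w/\nu)}\frac{dw}w$$
extends to a meromorphic function of finite order. Its zeros, with
multiplicity, are the points $-i(n+\frac12)\nu-i(n'+\frac12)/\nu$ with
$n,n'\in\N$, and its poles are their negatives. It tends to $1$ as
$\Re z\to-\infty$, uniformly in horizontal strips. See \cite{FKV}. Put
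$d_j=|G|b_j$ and $\nu=\sqrt{d_1/d_2}$, and define
$$\Phi_\Lambda(z)=\prod_\sigma\Phi^{\mathrm F}_\nu
\left(\frac{\dot z+c-\dot\sigma-i(d_1+d_2)/2}{\sqrt{d_1d_2}}\right).$$
The product runs over the expressions \eqref{reps} with $n_1,n_2<|G|$ for
which $\sigma$ and $z$ have the same coordinate in $G$.

\begin{lemma}\label{lem:Phi}
The function $\Phi=\Phi_\Lambda$ has order $\chi(\sigma)$ at $\sigma-c$.
It is unimodular on $A$ and satisfies \eqref{inv}. For $\tau=\tau_j$,
\begin{equation}\label{diff}
\Phi(z+\tau)=\bigl(1+\gamma(\tau)\la\tau,z\ra\bigr)\Phi(z).
\end{equation}
\end{lemma}

\begin{proof}
The zeros of the factors contribute $m(\sigma)$ at $\sigma-c$. Replacing
$(n_1,n_2,n_3)$ by $(|G|-1-n_1,|G|-1-n_2,p_3-1-n_3)$ shows that their
poles contribute $-m(K-\sigma)$.

A meromorphic function of finite order which tends to $1$ along the
negative real axis is determined by its divisor. By Lemma~\ref{lem:frame},
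this gives \eqref{diff} and $\Phi(z)=1/\overline{\Phi(\bar z)}$.

On each component, $\Phi(z)\Phi(-z)/\gamma(z)$ is the exponential of a
polynomial. By \eqref{diff} it is $L$-periodic, so on each component it is
a multiple of $e^{2\pi n\dot z/d_1}$ for some $n\in\Z$. It is unimodular
on $A$, so $n=0$. Since $L$ projects onto $G$, it is constant.
\end{proof}

\section{The Pentagon Relation}\label{sect:pentagon}

We use the self-dual Haar measure on $A$, and
$\wh f(t)=\int f(x)\la x,t\ra^{-1}dx$. The value of a distribution $U$ on
$k$ is written $U[k]$, and the \emph{spectrum} of $f$ is $\supp\wh f$. Let
$\W$ be the space of compactly supported $k$ with $\wh k\in L^1$. By
Wiener's lemma, $k/B\in\W$ whenever $k\in\W$ and $B$ is locally in $\W$
with no zero on $\supp k$. We write $f_k$ for the function with Fourier
transform $k\wh f$, and $f^y$ for $f(\cdot+y)$.

For $f=\la t,\cdot\ra$, the operator $f(\p)$ is the translation
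$T_t\xi=\xi^t$, and $f(\p+\q)=\gamma(t)\la t,\q\ra T_t$. It follows that
$f(\p+\q)=\gamma(\p)f(\q)\gamma(\p)^{-1}$ for all $f$.

Fix a measurable $\varphi:A\to\mathrm U(1)$. Set
$u_t(x)=\varphi(x+t)/\varphi(x)$ and, for $k_1,k_2\in\W$,
$$(k_1\star k_2)(t)=\wh{u_t}\bigl[\bar\gamma\,k_1\,k_2(t-\cdot)\bigr].$$
This function is supported in $\supp k_1+\supp k_2$. We call $f$
\emph{multiplicative} if $\wh f[k_1\star k_2]=\wh f[k_1]\,\wh f[k_2]$ for
all $k_1,k_2$.

\begin{lemma}\label{lem:star}
We have $k_1\star k_2\in\W$. If each $k_i$ is supported in a set
$[j_i-1,j_i+1]\times G$, then
$\|\wh{k_1\star k_2}\|_1\leq C\|\wh k_1\|_1\|\wh k_2\|_1$ with $C$
independent of the $j_i$. The relation \eqref{pent} holds if and only if
$\varphi$ is multiplicative.
\end{lemma}

\begin{proof}
The operator $R=\wh k_2(\p)\wh k_1(\p+\q)$ is conjugate to
$\wh k_2(\p)\wh k_1(\q)$. Write $\wh k_i=\wh k_i*\wh\theta_i$, where
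$\theta_i$ is a translate of a fixed smooth cutoff. Then $R$ is an average
of trace class operators which all have the same trace norm, so
$\|R\|_1\leq C\|\wh k_1\|_1\|\wh k_2\|_1$. The formula
$\Tr(f_2(\p)f_1(\q))=\int f_1\int f_2$ gives, for bounded $f_1$, $f_2$,
$$\Tr\bigl(Rf_1(\p+\q)f_2(\p)\bigr)=\wh f_1[k_1]\,\wh f_2[k_2].$$
In particular $\Tr(R\la s,\q\ra T_t)=\bar\gamma(s)k_1(s)k_2(t-s)$, and
therefore $\Tr(R\,u_t(\q)T_t)=(k_1\star k_2)(t)$.

The functional $f\mapsto\Tr(R\varphi(\q)^{-1}f(\p)\varphi(\q))$ is given
by an $L^1$ function of norm at most $\|R\|_1$. We have just computed it
on characters, so it equals $\wh f[k_1\star k_2]$. This proves the bound.
It also shows that $\varphi$ is multiplicative exactly when
$\varphi(\q)^{-1}\varphi(\p)\varphi(\q)-\varphi(\p+\q)\varphi(\p)$ has
zero trace against every $R$. An operator with this property has zero
Schwartz kernel.
\end{proof}

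The product $\star$ commutes with the multiplication by characters, so a
multiplicative $f$ satisfies $f_{k_1}f_{k_2}=f_{k_1\star k_2}$. For
$h\in C_c^\infty$ put $B_h(t)=\wh{u_t}[h]$. If $k\in\W$, and if
$l\in C_c^\infty$ is $1$ near $\supp k-\supp h$, then
$B_h=(\gamma h)\star l$ near $\supp k$. So $B_h$ is locally in $\W$, and
\begin{equation}\label{E}
f_{kB_h}=(f_{\gamma h}\,f_l)_k .
\end{equation}
Expanding a test function on $A^2$ into products, we see that
multiplicativity is equivalent to the identity of distributions
\begin{equation}\label{E2}
\wh f(t)\,\wh{u_t}(s)=\gamma(s)\wh f(s)\wh f(t-s),
\end{equation}
where the left side is integrated in $s$ first. The two elementary
operations of the introduction visibly preserve \eqref{inv} and
\eqref{E2}.

\section{Difference equations}\label{sect:difference}

The following argument is the usual one for Faddeev's function (see
\cite{FKV,PT}), applied to all the equations \eqref{diff} at once.

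\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Take $\varphi=\Phi=\Phi_\Lambda$, and put
$F(t)=Ce^{\pi Q\dot t}/\Phi(t-c)$. The poles of $F$ form the semigroup
$\mathcal P=\supp m$, which lies over the closed cone
$\mathcal K\subset\C$ spanned by $-ib_1$ and $-ib_2$. We choose $C$ so
that the integral of $F$ along a small clockwise circle around $0$ is $1$;
contour integrals include the Haar measure of $G$. In horizontal strips,
$|F(t)|\asymp e^{\pi Q\Re t}$ as $\Re t\to-\infty$, and
$|F(t)|\asymp e^{2\pi\Re t\Im t}$ as $\Re t\to+\infty$. For $\tau=\tau_j$,
Lemmas~\ref{lem:frame} and \ref{lem:Phi} give
\begin{equation}\label{Fdiff}
\gamma(\tau)F(t-\tau)=(\la\tau,t\ra-1)F(t).
\end{equation}

For $\dot t\notin\mathcal K$, choose a contour $\mathcal C$, horizontal at
both ends, which passes above $\mathcal K$ and below $\dot t-\mathcal K$.
The integral
$$J(x)=\int_{\mathcal C}\gamma(s)F(s)F(t-s)\la s,x\ra\,ds$$
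is holomorphic in the strip $-Q/2<\Im x<Q/2-\Im t$. We claim that
\begin{equation}\label{Ram}
J(x)=F(t)\,u_t(x).
\end{equation}
By analytic continuation we may assume that $t\notin L$ and that $\Im t$
is very negative.

Let $I(s)=\gamma(s)F(s)F(t-s)$ and $I_1(s)=(\la\tau,t-s\ra-1)I(s)$. By
\eqref{Fdiff}, the poles of $I_1$ lie in
$\mathcal P\cup(t-\tau-\mathcal P)$, and
$I_1(s-\tau)=\gamma(\tau)(1-\la\tau,s\ra^{-1})I(s)$. The integrals of
$I_1(s)\la s,x\ra$ over $\mathcal C$ and over $\mathcal C-\tau$ therefore
agree. This says that
$$\bigl(\gamma(\tau)+\la\tau,x\ra\bigr)J(x)
=\bigl(\gamma(\tau)+\la\tau,x+t\ra\bigr)J(x-\tau).$$
The function $u_t$ satisfies the same equation, so $r=J/u_t$ extends to an
$L$-periodic meromorphic function on $A_\C$. The substitution
$s\mapsto t-s$ and \eqref{inv} give $r(-x-t)=r(x)$.

The poles of $r$ lie in $L-c$ or in $L-c-t$, and this symmetry exchanges
the two cosets. The point $x_1=-\tau_1-c$ lies in the strip. Here
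$\Phi(x_1)$ is finite because $\chi(-\tau_1)=0$, and $\Phi(x_1+t)\neq0$
because $t\notin L$. So $r$ is regular at $x_1$, and hence everywhere.

Push $\mathcal C$ down to a horizontal line below $t$. It crosses finitely
many points of $\mathcal P$. As $\Re x\to-\infty$, the pole at $0$
contributes $F(t)$ and all other terms tend to $0$. So $r\to F(t)$ at
$-\infty$, and by symmetry at $+\infty$. Since $r$ has the period $id_1$,
it is bounded, and \eqref{Ram} follows.

Now fix a small $\Im t>0$ and take for $\mathcal C$ the line
$\Im s=\Im t/2$. For $-Q/2<\Im x<-\Im t$, divide \eqref{Ram} by $F(t)$ and
let $\Re t\to-\infty$. Dominated convergence gives
$$1/\Phi(x)=\int_{\R+i0}\gamma(s)e^{-\pi Q\dot s}F(s)\la s,x\ra\,ds .$$
By \eqref{inv} and unimodularity, $\overline{F(-\bar s)}$ is a constant
multiple of $\gamma(s)e^{-\pi Q\dot s}F(s)$, and the pole at $0$ shows
that the constant is $1$. Hence $\wh\Phi$ is the boundary value of $F$
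from above. Letting $\Im t$ decrease to $0$ in \eqref{Ram} gives
\eqref{E2} for $f=\Phi$, and Lemma~\ref{lem:star} gives \eqref{pent}.
\end{proof}

In the opposite direction, most of the work goes into recovering the
equations \eqref{diff} from the pentagon relation.

\begin{proposition}[Main step]\label{MainStep}
Let $\varphi$ be a quantum dilogarithm over $A$. After applying the two
elementary operations if necessary, there is a number $Q>0$ for which the
following holds, with $c=iQ/2$.
\begin{enumerate}
\item[(a)] $\varphi$ extends meromorphically to $A_\C$, without poles in
$\Im z<Q/2$. As $y\to-\infty$ in $\R$, $\varphi^y\to1$ in
$L^2_{\mathrm{loc}}(A)$. In every horizontal strip, $|\varphi(z)|\asymp1$
as $\Re z\to-\infty$.
\item[(b)] Let $m(\sigma)\geq0$ be the multiplicity of $\sigma-c$ as a
zero of $\varphi$. Then $m(0)=1$, and
$\mathcal P'=\supp m\setminus\{0\}$ is nonempty and lies in
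$\Im\sigma\leq-\beta$ for some $\beta>0$.
\item[(c)] If $\tau\in\mathcal P'$ is not a sum of two elements of
$\mathcal P'$, then
$$\varphi(z+\tau)=\bigl(1+\gamma(\tau)\la\tau,z\ra\bigr)\varphi(z).$$
\end{enumerate}
\end{proposition}

\section{Proof of Proposition \ref{MainStep}}

Let $\varphi$ be a quantum dilogarithm, and $F=\wh\varphi$.

Fix a smooth partition of unity $\omega_j(t)=\omega(\dot t-j)$, $j\in\Z$,
with $\omega$ supported in $[-1,1]$. Let $\mathfrak A$ be the completion
of $\W$ for the norm $\sum_j\|\wh{k\omega_j}\|_1$; this is Feichtinger's
space \cite{Fei}. By Lemma~\ref{lem:star}, $\star$ is a bounded product on
$\mathfrak A$, and $k\mapsto\varphi_k$ takes it to the pointwise product.
So the quotient $\mathfrak B$ of $\mathfrak A$ by the kernel of this map
is a commutative Banach algebra.

Let $X$ be the set of multiplicative functionals on $\mathfrak B$,
including $0$. It is compact and metrizable. We regard its elements as the
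Fourier transforms of multiplicative tempered distributions $f$, and write
$f\in X$. The formulas \eqref{E} and \eqref{E2} hold for them, and $f_k$
is a bounded function for $k\in\W$. The translations $f\mapsto f^y$ act
continuously on $X$, and $\varphi\in X$.

\begin{lemma}\label{lem:spec}
The spectrum of a nonzero $f\in X$ is a semigroup containing $0$. The
constant function $1$ belongs to $X$.
\end{lemma}

\begin{proof}
If $\wh f[k_1]\,\wh f[k_2]\neq0$, the spectrum meets
$\supp k_1+\supp k_2$. So it is a closed semigroup. If it does not contain
$0$, its projection to $\R$ is a closed semigroup which avoids $0$, and
therefore lies in an open half-line. Take $t_0$ in the spectrum with
$|\dot t_0|$ minimal, and $h$ with $B_h(t_0)\neq0$. The spectrum of
$f_{\gamma h}f_l$ avoids $t_0$, so \eqref{E} gives $f_k=0$ for all $k$
supported near $t_0$. This is a contradiction.

In particular $0\in\supp F$, so $\varphi_k=0$ implies $k(0)=0$ by Wiener's
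lemma. Since $u_0=1$, the functional $k\mapsto k(0)$ is multiplicative.
\end{proof}

\begin{lemma}\label{lem:orbit}
There is an $f\neq1$ in $X$ such that $f^y\to1$ as $y\to-\infty$ or as
$y\to+\infty$.
\end{lemma}

\begin{proof}
We first construct a neighborhood of $1$ which contains no other complete
orbit. For $f\in X$ put $\varepsilon=f-1$. Then \eqref{E} becomes
$$\varepsilon_{k\ell_h}=(\varepsilon_{\gamma h}\,\varepsilon_l)_k,\qquad
\ell_h(t)=\bigl(\wh{u_t}-\delta_0-\gamma(t)\delta_t\bigr)[h].$$
Fix $t_0\in A$. The distribution
$\wh{u_{t_0}}-\delta_0-\gamma(t_0)\delta_{t_0}$ cannot vanish both near
$0$ and near $t_0$. Indeed, for $t_0=0$ it is $-\delta_0$. For $t_0\neq0$,
the unimodular function $u_{t_0}$ would have two Bohr--Fourier
coefficients of modulus $1$, against Bessel's inequality. So
$\ell_h(t_0)\neq0$ for some $h$ supported very close to $0$ or to $t_0$.
In the second case we can take $l$ supported close to $0$. Thus, for all
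$k$ supported near $t_0$,
\begin{equation}\label{iso}
\varepsilon_k=(\varepsilon_{h'}\,\varepsilon_{h''})_{k/\ell_h},
\end{equation}
where $h'$, $h''$ depend only on $t_0$, and $h'$ is supported in
$[-1,1]\times\{0\}$.

Fix $k_0\in C_c^\infty$ equal to $1$ on this interval. A partition of
unity gives finitely many $h_i''$ and a constant $C$, independent of $f$,
such that
$$\|\varepsilon_{k_0}\|_\infty\leq
C\|\varepsilon_{k_0}\|_\infty\max_i\|\varepsilon_{h_i''}\|_\infty .$$
The function $n(f)=2C\max_{i,g}|\varepsilon_{h_i''}(0,g)|$ is continuous
on $X$. If $n(f^y)\leq1$ for all $y\in\R$, then $\varepsilon_{k_0}=0$, and
$f=1$ by \eqref{iso}.

Next, $1$ is not isolated in $X$. Shilov's idempotent theorem
\cite[Theorem~3.5.1]{Kan} states that the characteristic function of a
compact open set of characters of a commutative Banach algebra is the
Gelfand transform of an element. If $1$ were isolated, we would get
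$k\in\mathfrak A$ with $k(0)=1$ on which every $\varphi^y$ vanishes, since
$\varphi\neq1$ by \eqref{inv}. Then $\varphi_k=0$, contradicting
Lemma~\ref{lem:spec}.

Take $f_j\to1$ with $f_j\neq1$, and let $y_j$ be a real number of least
absolute value with $n(f_j^{y_j})=1$. Then $|y_j|\to\infty$. After passing
to a subsequence, the $y_j$ have the same sign and $f_j^{y_j}$ converges
to some $f$. We have $n(f)=1$, and $n(f^y)\leq1$ for all $y$ of the
opposite sign. Every limit point of this half-orbit has its whole orbit in
$\{n\leq1\}$, so it equals $1$.
\end{proof}

After a reflection we may assume that $f^y\to1$ as $y\to-\infty$. The next
lemma transfers this property to $\varphi$. We write $\dot\p$ and $\dot\q$
for the momentum and position operators in the real variable.

\begin{lemma}\label{lem:limit}
As $y\to-\infty$, $\varphi^y\to1$ in $L^2_{\mathrm{loc}}(A)$.
\end{lemma}

\begin{proof}
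\emph{Step 1.} The distribution $f$ of Lemma~\ref{lem:orbit} is not
invariant under $\R$, so $v=f_k\neq0$ for some $k\in C_c^\infty$ vanishing
near $\{0\}\times G$. Note that $v\to0$ at $-\infty$. Let
$\wh\xi\in C_c^\infty$ and $z\in A$, and test \eqref{E2} against
$k(t)\la t,z\ra\la s,y\ra(\xi,\la s,\q\ra T_t\xi)$. The left side is
$(\varphi^y\xi,v^z(\p)\varphi^y\xi)$. On the right side, $\wh f(s)$ is
replaced by $\wh{f^y}(s)$, which tends to $\delta_0$. Hence
\begin{equation}\label{weak}
(\varphi^y\xi,v^z(\p)\varphi^y\xi)\to(\xi,v^z(\p)\xi)
\qquad(y\to-\infty),
\end{equation}
and by density this holds for all $\xi\in L^2$.

Rescale $k$ so that $w=1-\Re v$ has infimum $0$. Choose $z_n$ with
$w(z_n)\to0$ such that $w^{z_n}$ converges locally uniformly, to $w_*$
say. Then $w_*\geq0$, and $w_*(x)\leq Cx^2$ for $x\in\R$. On each
component, $w_*$ is real analytic with mean value $1$, so its zeros are
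discrete.

Let $\xi_M(x)=\xi_1(\dot x/M)$, where $\xi_1\in C_c^\infty(\R)$ is $1$ on
$[-1,1]$. Since $\|\dot\p\xi_M\|^2=O(1/M)$, \eqref{weak} gives
\begin{equation}\label{small}
\lim_{n\to\infty}\lim_{y\to-\infty}\int w^{z_n}|\wh{\varphi^y\xi_M}|^2
=\int w_*|\wh{\xi_M}|^2\leq C/M .
\end{equation}

\emph{Step 2.} Put
$\mu(\xi)=\lim_{T\to\infty}\limsup_{y\to-\infty}
\|1_{\dot\p\leq-T}\varphi^y\xi\|$. Each $w^{z_n}$ tends to $1$ at
$-\infty$, so $\mu(\xi_M)^2\leq C/M$. For $\xi\in C_c^\infty$ and large
$M$ we have $\xi=\xi\xi_M$, while
$\|1_{\dot\p\leq-2T}\,\xi(\q)1_{\dot\p>-T}\|\to0$ as $T\to\infty$. So
$\mu(\xi)\leq\|\xi\|_\infty\mu(\xi_M)$. It follows that $\mu=0$ on $L^2$.

\emph{Step 3.} Let $\varphi_\infty\in X$ be a weak-$*$ limit point of
$\varphi^y$ as $y\to-\infty$. By \eqref{small} and weak lower
semicontinuity, $\int w_*|\wh{\varphi_\infty\xi_M}|^2\leq C/M$. Letting
$M\to\infty$ shows that the spectrum of $\varphi_\infty$ lies in the zero
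set of $w_*$. So $\wh{\varphi_\infty}$ is a discrete sum of point masses.
If $\varphi_\infty\neq0$, the mass at $0$ is nonzero by
Lemma~\ref{lem:spec}, and it is $1$ by multiplicativity. Since
$|\varphi_\infty|\leq1$, Bessel's inequality then gives
$\varphi_\infty=1$. The set of limit points is connected, so
$\varphi^y\to1$ or $\varphi^y\to0$. In the first case the convergence
holds in $L^2_{\mathrm{loc}}$, because $|\varphi|=1$.

\emph{Step 4.} Suppose that $\varphi^y\to0$. Then
$1_{|\dot\p|\leq T}\varphi^y\xi\to0$, and with Step~2 we get
\begin{equation}\label{H}
\|1_{\dot\p\leq T}\,\varphi^y\xi\|\to0\quad\text{for all }T
\text{ and all }\xi\in L^2 .
\end{equation}
Say that a bounded family $\zeta_y$ in $L^2$ \emph{escapes} if its spectra
lie in a fixed compact set and $\|1_{\dot\q\geq-T}\zeta_y\|\to0$ for every
$T$. We claim that in this case
\begin{equation}\label{H2}
\|1_{\dot\p\leq0}\,\varphi\zeta_y\|\to0,\qquad
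\|1_{\dot\p\geq0}\,\bar\varphi\zeta_y\|\to0 .
\end{equation}

The second statement follows from the first by conjugation. For the first,
work on one component, and use a sampling expansion
$\zeta_y=\sum_j\zeta_y(j\alpha)\,\vartheta(\cdot-j\alpha)$ with $\alpha>0$
small and $\vartheta$ a Schwartz function. The samples are bounded in
$\ell^2$, and those with $j\geq-T$ tend to $0$ in $\ell^2$ for every $T$.
Let $\varrho$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$, and put
$e_j=\varrho(\dot\p)\bigl(\varphi\,\vartheta(\cdot-j\alpha)\bigr)$. The
norms $\|(1+(\dot\q-j\alpha)^2)e_j\|$ are bounded, so
$|(e_i,e_j)|\leq C(1+|i-j|)^{-2}$. Also $\|e_j\|\to0$ as $j\to-\infty$, by
\eqref{H}. By Schur's test, the Gram matrix of the $e_j$ is bounded, and
its restriction to $j<-T$ has norm tending to $0$ as $T\to\infty$. This
proves \eqref{H2}.

Put $U_y=\varphi^y(\p)$. After a Fourier transform, \eqref{H} says that
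$U_y\xi$ escapes whenever $\xi$ has compact spectrum. Fix such a
$\xi\neq0$. Conjugating \eqref{pent} by $\la y,\q\ra$ gives
$$\bar\varphi(\q)\,U_y\varphi(\q)\xi
=\gamma(\p)T_y\,\varphi(\q)\,T_{-y}U_y\gamma(\p)^{-1}\xi .$$
Approximate $\varphi(\q)\xi$ by vectors with compact spectrum. By
\eqref{H2}, the part of the left side in $\dot\p\geq0$ tends to $0$. The
family $T_{-y}U_y\gamma(\p)^{-1}\xi$ also escapes, so the part of the
right side in $\dot\p\leq0$ tends to $0$. But both sides have norm
$\|\xi\|$. This contradiction finishes the proof.
\end{proof}

By \eqref{inv}, we also have $(\varphi/\kappa\gamma)^y\to1$ in
$L^2_{\mathrm{loc}}$ as $y\to+\infty$. So $\varphi_k$ tends to $k(0)$ at
$-\infty$ and to $0$ at $+\infty$, for every $k\in\W$.

\begin{lemma}\label{lem:cont}
On $A\setminus\{0\}$, the distribution $F$ is a function which is locally
in $\W$ and has no zero.
\end{lemma}

\begin{proof}
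A bounded holomorphic function on a half-plane cannot have different
limits at the two ends of the boundary, by Lindel\"of's theorem. So if a
bounded function on $\R$ with compact spectrum has different limits at
$\pm\infty$, its spectrum accumulates at $0$ from both sides.

Let $k\in C_c^\infty$ be supported in a small interval around $0$, with
$k(0)=1$. Applying this remark to $\varphi_k$, we see that the semigroup
$\supp F$ contains $\R$. It is therefore $\R\times G'$ for a subgroup $G'$
of $G$, and $\varphi$ is invariant under the annihilator of $G'$. By
\eqref{inv} this annihilator is trivial, so $\supp F=A$.

For $t\neq0$, the function $(u_t/\la t,\cdot\ra)_k$ tends to $\gamma(t)$
at $+\infty$, and to $0$ at $-\infty$ once $-t\notin\supp k$. So
$\supp\wh{u_t}$ accumulates at $t$ from both sides.

Let $I$ be a compact interval in $A\setminus\{0\}$. For each $t\in I$ we
can now find $h$, supported in the interior of $I$ and away from $t$, with
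$B_h(t)\neq0$. Use \eqref{E} with these $h$ and a partition of unity. For
some $k_0\in C_c^\infty$ equal to $1$ on $I$, we obtain
$\varphi_{k_0}=\mathcal T\varphi_{k_0}$, where $\mathcal T$ is a finite
sum
$$\mathcal Tv=\sum_i(v_{\gamma h_i}\,\varphi_{l_i})_{k_i}$$
and the $l_i$ vanish near $0$. The functions $\varphi_{l_i}$ tend to $0$
at both ends. Splitting off compactly supported parts, we write
$\mathcal T=\mathcal T_1+\mathcal T_2$, where $\mathcal T_1$ has norm at
most $\frac12$ on $L^1$ and on $L^\infty$, and $\mathcal T_2$ maps
$L^\infty$ to $L^1\cap L^\infty$. Then
$\varphi_{k_0}=\sum_n\mathcal T_1^n\mathcal T_2\varphi_{k_0}$ is in $L^1$.
So $F$ is locally in $\W$ away from $0$.

For each $t\neq0$, \eqref{E2} now reads
\begin{equation}\label{pointwise}
F(t)\wh{u_t}(s)=\gamma(s)F(s)F(t-s)\qquad(s\neq0,t).
\end{equation}
Since $F\neq0$ on a dense open set, the right side is not identically $0$.
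So $F(t)\neq0$.
\end{proof}

The parameter $Q$ appears in the next lemma. Let $\tilde\varphi$ be the
distribution with Fourier transform $\gamma F$.

\begin{lemma}\label{lem:Q}
After a shift by some $a\in G$ with $2a=0$, there are $Q>0$ and
$\kappa_1\neq0$ such that
\begin{equation}\label{sym}
\overline{F(-t)}=e^{-\pi Q\dot t}\gamma(t)F(t),\qquad
F(t)=\kappa_1e^{\pi Q\dot t}\tilde\varphi(t).
\end{equation}
\end{lemma}

\begin{proof}
Put $F^\sharp(t)=\bar\gamma(t)\overline{F(-t)}$. From
$\overline{u_t(x)}=u_{-t}(x+t)$ we find that $F^\sharp$ also satisfies
\eqref{pointwise}. So $\rho=F^\sharp/F$ satisfies
$\rho(s)\rho(s')=\rho(s+s')$ whenever $s$, $s'$ and $s+s'$ are nonzero,
and it extends to a continuous homomorphism $A\to\C^*$. The identity
$F^{\sharp\sharp}=F$ shows that $\rho$ is real. Hence
$\rho(t)=e^{-\pi Q\dot t}\la a,t\ra$ with $Q\in\R$ and $2a=0$, and the
shift by $a$ removes the second factor.

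This proves the first identity away from $0$. Near $0$, both sides are
Fourier transforms of bounded functions, so they differ by a multiple of
$\delta_0$. These bounded functions have the same limit at $-\infty$, so
the multiple is zero.

The Fourier transform of $\gamma$ is a unimodular multiple of
$\bar\gamma$. So the Fourier transform of
$\bar\varphi(x)=\bar\kappa\bar\gamma(x)\varphi(-x)$, which is
$\overline{F(-t)}$, is a multiple of $\gamma\tilde\varphi$. This gives the
second identity.

Let $k\in C_c^\infty$ be supported in $\R\times\{0\}$, with $\int k=1$,
and put $k_T=k(\cdot-T)$. The Fourier transform of $\gamma k_T$ is
concentrated near $T$, where $\varphi$ is close to $\kappa\gamma$. So
$|F[\gamma k_T]|\to1$ as $T\to+\infty$. By the first identity,
$e^{-\pi QT}F[\gamma k_T]=\wh{\bar\varphi}[e^{\pi Q(\dot t-T)}k_T]$, which
is bounded. Hence $Q\geq0$. If $Q=0$, then $\tilde\varphi=\bar\varphi$ and
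$F$ is a bounded function. By the Riemann--Lebesgue lemma every
$\varphi_k$ would tend to $0$ at $-\infty$, which is false.
\end{proof}

Put $c=iQ/2$ and
$$\Sigma(t)=e^{\pi i\dot t^2/2-\pi Q\dot t/2}F(t),$$
and define $\psi$ by $\wh\psi=\Sigma$. By \eqref{sym}, the Fourier
transform of $\bar\psi$ is $\gamma_G\Sigma$. For a holomorphic function
$v$ we write $v^*(z)=\overline{v(\bar z)}$.

\begin{lemma}\label{lem:strip}
The function $\varphi$ is holomorphic and has no zero in $|\Im z|<Q/2$.
The distribution $F$ is the boundary value of
\begin{equation}\label{selfdual}
F(t)=\kappa_1e^{\pi Q\dot t}/\varphi(t-c),\qquad0<\Im t<Q/2 .
\end{equation}
The function $\psi$ is holomorphic in $|\Im z|<Q/4$, and bounded in closed
substrips, where it tends uniformly to $1$ as $\Re z\to-\infty$. For
$|\Im x|<Q/4$ we have, as distributions in $t\in A$,
\begin{equation}\label{main}
\Sigma(t)\,u_t(x-\dot t/2)=\bigl(\psi^*(\cdot+x)\,\psi\bigr)^{\wedge}(t).
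\end{equation}
\end{lemma}

\begin{proof}
If $k$ is supported in $[j-1,j+1]\times G$, then \eqref{sym} gives
\begin{equation}\label{decay}
\|\varphi_k\|_\infty\leq C\min(1,e^{\pi Qj})\|\wh k\|_1 .
\end{equation}
Summing over the partition $\omega_j$ proves the statements about $\psi$.
It also shows that $\varphi$ and $\tilde\varphi$ extend holomorphically to
$0<\Im z<Q/2$. In this strip $\tilde\varphi(z)=\varphi^*(z-c)$ by
\eqref{sym}, and $\varphi\to1$ as $\Re z\to-\infty$, locally uniformly in
$\Im z$. Moreover $\tilde\varphi$ is bounded in closed substrips, and is
$O(1/\Im z)$ near $A$. So $\Sigma$ is the boundary value of a function
which is holomorphic in the same strip. Using
$\overline{\Sigma(-\bar t)}=\gamma_G(t)\Sigma(t)$ when $\Re t>0$, we get
$|\Sigma(t)|\leq C(\Im t)\,e^{-\pi(Q/2-\Im t)|\Re t|}$. In particular,
$\psi(y)=O(e^{-2\pi\theta\dot y})$ at $+\infty$ for every $\theta<Q/2$.

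For $k\in C_c^\infty(A\setminus\{0\})$, put $U(x)=\int k(t)u_t(x)\,dt$. By
Lemma~\ref{lem:cont} and \eqref{E},
$$\wh U[h]=F[(k/F)B_h]=(\varphi_{\gamma h}\varphi_l)_{k/F}(0).$$
If $h$ is supported in $[j-1,j+1]\times G$, one of the two factors has
spectrum near $-|j|$. By \eqref{decay},
$\wh U[h]=O(e^{-\pi Q|j|}\|\wh h\|_1)$, so $U$ is smooth. Now
$\varphi(x)U(x)=\int k(t)\varphi(x+t)\,dt$, and $k$ can be chosen to make
the right side nonzero at any given point. So $\varphi$ is smooth. By
\eqref{decay}, it is the sum of a function holomorphic near $A$ and of a
bounded function with spectrum in $\dot t\geq0$. Hence its extension is
continuous up to $A$. Schwarz reflection continues it meromorphically to
$|\Im z|<Q/2$, with $\varphi^*=1/\varphi$. This gives \eqref{selfdual}.

By \eqref{decay} we may integrate \eqref{E2} in $s$ against
$\la s,x-\dot t/2\ra$, for $x\in A$. The result is
\begin{equation}\label{conv}
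\Sigma(t)\,u_t(x-\dot t/2)
=\int\gamma_G(s)\Sigma(s)\Sigma(t-s)\la s,x\ra\,ds ,
\end{equation}
which is \eqref{main} for real $x$. Both sides are boundary values of
functions holomorphic in $0<\Im t<Q/2$, where the integral is taken along
$\Im s=\Im t/2$. So \eqref{conv} holds in this strip. If $\Sigma(t)=0$
there, the integral vanishes for all $x\in A$, so
$\Sigma(s)\Sigma(t-s)$ vanishes identically. This contradicts
Lemma~\ref{lem:cont}. Thus $\varphi$ has no zero or pole in
$|\Im z|<Q/2$, and \eqref{main} extends analytically in $x$.
\end{proof}

We now expand the pentagon relation at $-\infty$. Put $\eta=1-\psi$. Then
\eqref{main} becomes
\begin{equation}\label{lin}
E_x(t)\,\wh\eta(t)=H_x(t),
\end{equation}
where $H_x$ is the Fourier transform of $\eta^*(\cdot+x)\,\eta$ and
$$E_x(t)=1+\gamma_G(t)\la t,x\ra-u_t(x-\dot t/2).$$
The right side of \eqref{lin} is quadratic in $\eta$. Note that $E_x(t)$
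vanishes for all $x$ exactly when $t$ satisfies the difference equation of
Proposition~\ref{MainStep}(c).

\begin{lemma}\label{lem:rate}
The function $\eta$ decays exponentially at $-\infty$.
\end{lemma}

\begin{proof}
Fix $0<\alpha<Q/8$, and take $x=x'+i\alpha$ with $x'\in A$. On the lines
$\Im z\in[\alpha/2,3\alpha/2]$, we have $\varphi\to1$ at $-\infty$ and, by
\eqref{inv}, $\varphi/\kappa\gamma\to1$ at $+\infty$. So in the strip
$|\Im t|\leq\alpha$ we have $E_x(t)\to1$ as $\Re t\to+\infty$, and
$E_x(t)\sim\gamma_G(t)\la t,x\ra$ as $\Re t\to-\infty$.

No $t\in A$ is a zero of all these $E_x$, since
$1+\gamma(t)\la t,\cdot\ra$ is not unimodular. By compactness, there are
$x_1,\dots,x_n$ such that the functions
$G_j(t)=(1+e^{2\pi\alpha\dot t})E_{x_j}(t)$ have no common zero in $A$.
The quotients $G_j^*/\sum_iG_iG_i^*$ are then holomorphic, with
exponential decay, in a thin strip around $A$. They are therefore the
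Fourier transforms of functions $\Gamma_j(y)=O(e^{-\lambda|\dot y|})$, for
some $\lambda>0$.

By \eqref{lin}, $G_j\wh\eta$ is the Fourier transform of
$$N_j=\eta^*(\cdot+x_j)\,\eta+\bar\eta(\cdot+x_j')\,\eta(\cdot-i\alpha),$$
so $\eta=\sum_j\Gamma_j*N_j$. In each of the two terms, one factor is
evaluated on $A$ and the other tends to $0$ at $-\infty$. Hence
$M(y)=\max_g|\eta(y,g)|$ satisfies
$$M(y)\leq\int_\R e^{-\lambda|y-y'|}\,o(y')M(y')\,dy',$$
with $o$ bounded and tending to $0$ at $-\infty$. For large $T$, the part
$y'<-T$ of the integral defines an operator of norm at most $\frac12$ on
$L^\infty$ and on $e^{\lambda y/2}L^\infty$. The remaining part is
$O(e^{\lambda y/2})$. Iterating gives $M(y)=O(e^{\lambda y/2})$.
\end{proof}

Let $\beta\in(0,\infty]$ be the supremum of the $\theta>0$ for which
$e^{-2\pi\theta\dot y}\eta\in L^2$. Then $\wh\eta$ is holomorphic in
$-\beta<\Im t<0$. For $x\in A$, the function $H_x$ is holomorphic in the
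strip $-2\beta<\Im t<0$ of twice the width, and bounded in closed
substrips.

Split the Fourier integral of $\psi$ at $\dot y=0$. This shows that
$\Sigma$ continues to $-\beta<\Im t<Q/2$, with a single simple pole at
$0$, and equals $-\wh\eta$ below $A$. In closed substrips, $\Sigma$ tends
to $0$ at infinity, and its $L^2$ norms on horizontal lines are bounded
away from the pole. By \eqref{selfdual} and reflection, $\varphi$ is
meromorphic in $|\Im z|<Q/2+\beta$. So \eqref{lin} holds for $x\in A$ and
$-\beta<\Im t<0$.

\begin{lemma}\label{lem:pole}
The function $\varphi$ has no pole in $-Q/2-\beta<\Im z<Q/2$. The number
$\beta$ is finite, and $|\varphi(z)|\asymp1$ as $\Re z\to-\infty$ in
$|\Im z|\leq\beta/2$. Finally, $\Sigma$ continues meromorphically to
$\Im t>-2\beta$, and has a pole on the line $\Im t=-\beta$.
\end{lemma}

\begin{proof}
For $-\beta<\Im t<0$ we have
\begin{equation}\label{Hx}
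H_x(t)=\int_{\Im s=\Im t/2}\gamma_G(s)\Sigma(s)\Sigma(t-s)\la s,x\ra\,ds .
\end{equation}
If $\wh\eta(t)=0$, this vanishes for all $x$ at which $E_x(t)$ is finite,
hence for all $x\in A$. As before, this is impossible. With
Lemma~\ref{lem:cont} and \eqref{selfdual}, this proves the first claim.

Take $t=-i\theta$ with $0<\theta<\beta$, and put
$P_\theta(x)=e^{-\pi\theta\dot x}|\varphi(x-i\theta/2)|^2$. Then
\eqref{lin} reads
$$\bigl(2\cosh(\pi\theta\dot x)-P_\theta(x)\bigr)\,\wh\eta(-i\theta)
=e^{-\pi\theta\dot x}\int\overline{\eta(y+x)}\,\eta(y)\,
e^{-2\pi\theta\dot y}\,dy .$$
The right side is positive at $x=0$. By the Cauchy--Schwarz inequality,
its modulus is largest there. So $2-P_\theta(0)$ never vanishes, and it
stays positive because it tends to $1$ as $\theta\to0$. We conclude that
\begin{equation}\label{bound}
\bigl|2\cosh(\pi\theta\dot x)-P_\theta(x)\bigr|\leq2-P_\theta(0)\leq2 .
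\end{equation}

If $\beta=\infty$, then $\log P_{2y}(x)$ is a harmonic function of
$(x,y)\in\R\times(Q/2,\infty)$. It is at most $\log2$ when $x=0$, and at
least $\log(4\sinh^2\pi xy)$ everywhere. This contradicts the mean value
property on the circle of radius $R$ centered at $(0,2R)$, for large $R$.
So $\beta<\infty$.

For small $\theta$, the middle term of \eqref{bound} is at most $3/2$.
Therefore $P_\theta(x)\asymp\cosh(\pi\theta\dot x)$ for large $|\dot x|$,
uniformly in $0<\theta<\beta$. With reflection, this gives the estimate
for $|\varphi|$.

By \eqref{inv} and \eqref{selfdual}, $1/u_t(-\dot t/2)$ is a constant
multiple of
$$\Sigma(t-\dot t/2+c)\,\Sigma(\dot t/2+c).$$
For $-2\beta<\Im t<0$, both arguments lie in the strip where $\Sigma$ is
known. So $\wh\eta=H_0/E_0$ is meromorphic there. In closed substrips,
$|\wh\eta(t)|\leq C|\Sigma(\dot t/2+c)|$ for large $|\Re t|$. If there
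were no pole on $\Im t=-\beta$, then $\wh\eta$ would be holomorphic in a
strip around this line, with bounded $L^2$ norms on horizontal lines. By
the Paley--Wiener theorem, this contradicts the definition of $\beta$.
\end{proof}

We can now finish. Let $\tau$ be a pole of $\Sigma$ with
$\Im\tau=-\beta$. Since $H_x$ is regular at $\tau$, \eqref{lin} gives
$E_x(\tau)=0$ for all $x\in A$. This is the difference equation of (c) for
this $\tau$. It continues $\varphi$ to $A_\C$. It also propagates the
absence of poles downwards, and the estimate $|\varphi|\asymp1$ to every
horizontal strip. With Lemma~\ref{lem:limit}, this proves (a).

By reflection, $\varphi$ has no zero in $\Im z>-Q/2$. By \eqref{selfdual},
$m(\sigma)$ is the order of the pole of $\Sigma$ at $\sigma$. This proves
(b).

By (a) and \eqref{inv}, each horizontal strip contains finitely many
points of $\mathcal P'$, and in it
$|\Sigma(s)|\asymp e^{\pi(\Im s-Q/2)|\Re s|}$ at infinity. The contour in
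\eqref{Hx} passes above $\mathcal P'\cup\{t\}$ and below
$\{0\}\cup(t-\mathcal P')$. Deforming it, we continue $H_x$
holomorphically to every $t$ with $\Im t<0$ for which these two sets are
disjoint, namely to every such $t$ outside $\mathcal P'+\mathcal P'$. If
$\tau$ is as in (c), then $\Sigma$ has a pole at $\tau$ and $H_x$ does
not. So $E_x(\tau)=0$ for all $x\in A$, which proves (c). \qed

\section{Proof of the main Theorem \ref{thm:main}}

Normalize $\varphi$ as in Proposition~\ref{MainStep}, and put $K=2c$. By
\eqref{inv}, the order of $\varphi$ at $\sigma-c$ is
$\chi(\sigma)=m(\sigma)-m(K-\sigma)$. The two terms have disjoint
supports, and $\chi(K-\sigma)=-\chi(\sigma)$. Since $\varphi$ is
unimodular, $m(-\bar\sigma)=m(\sigma)$.

Let $T$ be the set of elements of $\mathcal P'$ which are not sums of two
elements of $\mathcal P'$, and let $L$ be the group it generates. By (b),
$T$ is nonempty and $\mathcal P'\subset L$.

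Take $\tau\in T$. By (c), $\chi(\sigma)-\chi(\sigma-\tau)$ is $1$ if
$\la\tau,\sigma-c\ra=-\gamma(\tau)$, and $0$ otherwise. Since $\chi(0)=1$
and $\chi(-\tau)\leq0$, we must have $\chi(-\tau)=0$ and
\begin{equation}\label{sign}
\gamma(\tau)\la\tau,c\ra=-1 .
\end{equation}
So \eqref{RR} holds for every $\tau\in T$. It has three consequences.

First, an element $\sigma\in\tau^\perp$ with $\Im\sigma$ very negative has
$\chi(\sigma)>\chi(\sigma-\tau)\geq0$. Such elements generate
$\tau^\perp$, so $\tau^\perp\subset L$.

Second, $\chi(K)=-1$ and $\chi(K+\tau)=0$, so $K+\tau\in\tau^\perp$. In
particular $K\in L$, and $\chi$ vanishes outside $L$.

Third, if $\tau'\in T$ is different from $\tau$, then $m(\tau')\geq1$ and
$m(\tau'-\tau)=0$. So $\la\tau,\tau'\ra=1$ and $m(\tau')=1$.

Let $p_\tau\leq\infty$ be the order of $\la\tau,\tau\ra$ in $\C^*$. If
$|T|\geq2$, then $m(\tau)=m(0)$, so $p_\tau\geq2$ by \eqref{RR}. An
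element $\sum n_\tau\tau$ lies in $\tau^\perp$ exactly when
$p_\tau\mid n_\tau$, which means $n_\tau=0$ if $p_\tau=\infty$. Iterating
\eqref{RR} therefore gives
\begin{equation}\label{chi}
\chi\Bigl(\sum n_\tau\tau\Bigr)=1+\sum\lfloor n_\tau/p_\tau\rfloor ,
\end{equation}
where $\lfloor n/\infty\rfloor$ is $0$ for $n\geq0$ and $-1$ for $n<0$. We
record three facts.
\begin{enumerate}
\item If $\tau$ occurs in a nontrivial relation among the elements of $T$,
then $p_\tau<\infty$.
\item If $p_\tau$ and $p_{\tau'}$ are finite, then
$p_\tau\tau=p_{\tau'}\tau'$. Indeed, their difference $\sigma$ satisfies
$\chi(\sigma)=\chi(-\sigma)=1$, so $\sigma=0$ by (b).
\item If $K=\sum k_\tau\tau$, then $p_\tau\mid k_\tau+1$ for every
$\tau\in T$.
\end{enumerate}
Recall also from \eqref{perp} that each $\tau^\perp$ has rank one. Below
we write $\tau_j=(-ib_j,g_j)$, and $p_j$ for $p_{\tau_j}$.

\medskip\noindent Case 1: $|T|\leq2$.

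If $T=\{\tau_1\}$, then $p_1$ is finite because $\tau_1^\perp\neq0$, and
we set $\tau_2=p_1\tau_1$. If $T=\{\tau_1,\tau_2\}$ and $p_1$ is finite,
then $p_1\tau_1$ and $\tau_2$ both lie in $\tau_1^\perp$ and satisfy a
relation. So $p_2$ is finite and $p_1\tau_1=p_2\tau_2$. By symmetry, the
only other possibility is $p_1=p_2=\infty$. In all three situations
$\tau_1^\perp=\Z\tau_2$. Also $K=-\tau_1-\tau_2$, by fact (3),
\eqref{chi} and $\chi(K)=-1$.

By \eqref{perp}, $g_2$ generates $G$, and $Nb_1b_2=1$ where $N=|G|$. Since
$K=(iQ,0)$, we have $g_1=-g_2$ and $Q=b_1+b_2$. By \eqref{sign},
$\gamma_G(g_1)=e^{\pi i(N-1)/N}$. Since $Q$ is real, $b=\sqrt N\,b_1$ is
real or has modulus $1$. The map $\sigma\mapsto-\bar\sigma$ preserves $T$.
If $b$ is real and different from $1$, this map must fix $\tau_1$, so that
$2g_1=0$ and $N\leq2$. We have obtained the data of type $A_{N-1}$.

\medskip\noindent Case 2: $|T|\geq3$.

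Any two elements of $T$ are orthogonal to a third, so they satisfy a
relation. Hence all the $p_\tau$ are finite, and $\delta=p_\tau\tau$ does
not depend on $\tau$. By fact (3) and $p_\tau\geq2$, the set $T$ is
finite, say $T=\{\tau_1,\dots,\tau_n\}$. From \eqref{chi} and
$\chi(K)=-1$ we get
$$K=(n-2)\delta-\sum\tau_j .$$
Write $\dot\delta=-id$, with $\Re d>0$. Then $Q=d\epsilon$, where
$\epsilon=\sum1/p_j-(n-2)$. Since $Q>0$, the number $d$ is real and
$\epsilon>0$. This forces $n=3$, and $(p_1,p_2,p_3)$ is one of $(2,2,p)$,
$(2,3,3)$, $(2,3,4)$, $(2,3,5)$.

The defining relations of $L$ are $p_j\tau_j=\delta$, by \eqref{chi} and
the orthogonality of the $\tau_j$. The projection $L\to G$ is onto by
\eqref{perp}. Its kernel is infinite cyclic, and contains $K$ as $r$ times
a generator, with $r\geq1$. The first coordinates of the elements of $L$
are multiples of $id/\operatorname{lcm}(p_j)$, so $r$ divides
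$\epsilon\operatorname{lcm}(p_j)$. This number is $1$ or $2$ for each of
the triples above. By fact (3), $r$ is prime to each $p_j$, hence odd. So
$r=1$, and $G=L/\Z K$ has the presentation in \eqref{disc}.

The number $\la\tau_j,K\ra=\la\tau_j,\tau_j\ra^{-1}$ has order $p_j$, so
$\tau_j^\perp\cap\C=\Z p_jK$. By \eqref{perp}, $b_j=1/(p_jQ)$. Thus
$d=1/Q$ and $Q^2=\epsilon$. The orthogonality of the $\tau_j$ and
\eqref{sign} now give the values of the form in \eqref{disc}. We have
obtained the data of type $D$ or $E$.

\medskip
In both cases we have identified $G$ isometrically with some $G_\Lambda$.
The function $\chi$ vanishes outside $L$, equals $1$ at $0$, and satisfies
\eqref{RR} for generators of $L$. These properties determine it, so
$\varphi$ and $\Phi_\Lambda$ have the same divisor.

The quotient $\varphi/\Phi_\Lambda$ is therefore holomorphic, and it has
the period $|G|\tau_1\in\C\setminus\R$. It is bounded in horizontal
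strips, at $-\infty$ by (a) and at $+\infty$ by \eqref{inv}. So it is
constant on each component, and the constant is $1$ by (a). Undoing the
elementary operations, and absorbing $g\mapsto-g$ into $\iota$, gives
Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Two quadratic forms with the same bicharacter differ by a factor
$\la a,\cdot\ra$ with $2a=0$. So the first statement follows from
Theorems~\ref{thm:exist} and \ref{thm:main}.

The bicharacter of $G_{A_{N-1}}$ takes the value $e(-1/N)$ on a generator
paired with itself. The cyclic groups $G_\Lambda$ of type $D$ or $E$ are
the following: the trivial group for $E_8$; $\Z/2$ for $E_7$; $\Z/3$ with
value $e(1/3)$ for $E_6$; and $\Z/4$ with value $e(n/4)$ for $D_n$ with
$n$ odd. Comparing these values gives the list. The corresponding
functions are not of type $A$, because for them the set $T$ has three
elements.
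\end{proof}

\end{document}
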